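\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\QCSP}{QCSP}
\DeclareMathOperator{\EQ}{EQ}
\newcommand{\G}{\mathcal G}
\newcommand{\cob}{\mathrm{co}\beta}
\newcommand{\gand}{\mathsf{and}}
\newcommand{\gor}{\mathsf{or}}
\newcommand{\gcert}{\mathsf{cert}}
\newcommand{\gread}{\mathsf{read}}
\newcommand{\gnand}{\mathsf{nand}}

\title{Infinitely many complexity classes for the\\ Quantified Constraint Satisfaction Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Constraint Satisfaction Problem over a finite constraint language is in P or NP-complete. For its quantified version, the QCSP, seven complexity classes were known to occur, namely P, NP, coNP, DP, $\Theta_2^P$, $\Pi_2^P$ and PSpace, and it was open whether there are others. For every $k$ we construct a finite constraint language whose QCSP is complete for $\cob_k$, the class of complements of problems solvable in polynomial time with $O(\log^k n)$ nondeterministic bits. Under the Exponential Time Hypothesis these problems, for $k\ge2$, form a strictly increasing chain, and none of them is in P, NP-hard or coNP-hard. More generally, no finite list of classes describes the QCSP unless NP is contained in subexponential time. The languages contain all constant relations and have weak near-unanimity polymorphisms of all arities. We also show that monotone duality, every surjective CSP, and circuit equivalence over every finite algebra are polynomial-time equivalent to QCSPs.
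\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite set of relations on a finite set $D$, called a \emph{constraint language}. The \emph{Quantified Constraint Satisfaction Problem} $\QCSP(\Gamma)$ asks whether a given sentence
$$Q_1v_1\dots Q_nv_n\;\; R_1(\dots)\wedge\dots\wedge R_s(\dots)$$
is true in $D$, where $Q_i\in\{\forall,\exists\}$ and $R_1,\dots,R_s\in\Gamma$. If only existential quantifiers are allowed, we get the Constraint Satisfaction Problem $\CSP(\Gamma)$. Bulatov \cite{Bulatov} and Zhuk \cite{ZhukCSP} proved that $\CSP(\Gamma)$ is in P if $\Gamma$ has a weak near-unanimity (WNU) polymorphism, and is NP-complete otherwise. In \cite{Strong} Zhuk presented the theory of strong subalgebras behind his proof. He used it to reprove the hardness part and the characterization \cite{BartoKozik} of the languages solvable by local consistency: they are the languages with WNU polymorphisms of all arities $n\ge3$.

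The corresponding classification of $\QCSP(\Gamma)$ has been sought for more than twenty years. On two elements the problem is in P or PSpace-complete \cite{Schaefer,CKS}. Polymorphisms were brought into the subject in \cite{BBCJK}. For languages containing all constant relations, Chen \cite{Chen} conjectured a criterion under which the only possibilities would be P, NP-complete and PSpace-complete. Zhuk and Martin \cite{Monsters} refuted this conjecture by finding coNP-complete, DP-complete and $\Theta_2^P$-complete problems, and they classified all languages with constants on three elements. Then Zhuk \cite{ZhukQCSP} proved that every $\QCSP(\Gamma)$ is in $\Pi_2^P$ or PSpace-complete, and found a $\Pi_2^P$-complete example. After this result the main question could be stated as follows.

\begin{question}\label{Q}
Is every $\QCSP(\Gamma)$ either in {\rm P} or complete for one of the classes {\rm NP}, {\rm coNP}, {\rm DP}, $\Theta_2^P$, $\Pi_2^P$, {\rm PSpace}? If not, does some finite list of classes suffice?
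\end{question}

To our knowledge, no QCSP was known that is plausibly outside P and yet neither NP-hard nor coNP-hard. We construct infinitely many. Let $\beta_k$ be the class of problems solvable in polynomial time with $O(\log^kn)$ nondeterministic bits.

\begin{thm}\label{Main}
For every $k\ge1$ there is a finite constraint language $\Gamma_k$ on $26k+12$ elements such that $\QCSP(\Gamma_k)$ is $\cob_k$-complete. The language $\Gamma_k$ consists of at most ternary relations, contains all constant relations, and has a semilattice polymorphism. The hardness holds already for sentences with prefix $\forall^*\exists^*$.
\end{thm}

The theorem is unconditional. It implies that both parts of Question~\ref{Q} have a negative answer unless NP is contained in subexponential time (Corollary~\ref{Subexp}). Under the Exponential Time Hypothesis, already $\Gamma_2$ is a counterexample to the first part, and the optimal running time for $\QCSP(\Gamma_k)$ is $2^{\Theta(\log^kN)}$ (Corollary~\ref{ETH}). Some hypothesis is necessary for such conclusions. We do not know whether $\mathrm P\ne\mathrm{NP}$ alone is enough, as it is in Ladner's theorem \cite{Ladner}.

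A semilattice operation generates WNU operations of all arities. So each $\CSP(\Gamma_k)$ is solved by local consistency, and the whole hierarchy lies inside the best behaved class of languages considered in \cite{Strong}.

The idea of the construction is as follows. An absorbing element, which switches constraints off, lets a sentence evaluate a circuit on its universal variables. Such elements appear in the hardness proofs of \cite{BBCJK,Monsters}. We show that the evaluation of circuits is all that these sentences can do. The task is then to design finitely many gates that allow arbitrary Boolean circuits on $\log^kN$ inputs, but not on more, where $N$ is the size of the sentence. A gate cannot count. It can, however, check that a list of combinatorial rectangles covers the equality relation on $m$ bits, and by the fooling set argument of communication complexity \cite{KN} such a list has at least $2^m$ entries. Thus a gate can certify that a union of sets is already the union of $\log N$ of them. Nesting $k$ such certificates gives the bound $\log^kN$. The bound has to hold for every sentence, including those that identify variables or replace them by constants, and this dictates the details.

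Intermediate complexity of a similar kind was found by Idziak, Kawa{\l}ek and Krzaczkowski \cite{IKK} for circuits over some nilpotent algebras. Their upper bound relies on an unproved hypothesis about circuits with modular gates, while ours needs no hypothesis.

In Section 2 we fix the notation. In Section 3 we define gate systems, construct the system $\G_k$, and formulate their properties. In Section 4 we derive Theorem~\ref{Main} and its consequences, and express three other problems as QCSPs. The properties stated in Section 3 are proved in Section 5.

\section{Preliminaries}

\subsection{Constraint languages}

A \emph{constant relation} is a unary relation $\{a\}$. An operation is a \emph{polymorphism} of $\Gamma$ if every relation of $\Gamma$ is closed under its coordinatewise application. A \emph{semilattice operation} is a binary operation that is idempotent, commutative and associative.

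We view a sentence as a game. The variables receive values in the order of the prefix, chosen by the universal or the existential player. The sentence is true if and only if the existential player has a strategy that always satisfies all the atoms.

\subsection{Limited nondeterminism}

Logarithms are to base 2. A problem $X$ belongs to $\beta_k$ if there are a polynomial-time predicate $V$ and a constant $c$ such that $x\in X$ exactly when $V(x,y)$ holds for some binary word $y$ of length $\lceil c\log^k|x|\rceil$; see \cite{KF,DT}. The class $\cob_k$ consists of the complements of these problems. We have
$$\mathrm P=\cob_1\subseteq\cob_2\subseteq\dots\subseteq\mathrm{coNP},$$
and every problem in $\cob_k$ is solvable in time $2^{O(\log^kN)}$.

Completeness refers to polynomial-time many-one reductions. A \emph{conjunctive reduction} computes in polynomial time either the answer or a list of instances, and in the latter case the input is positive exactly when all these instances are positive. The class $\cob_k$ is closed under conjunctive reductions, because a position in the list can be guessed with $O(\log N)$ bits.

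The \emph{Exponential Time Hypothesis} (ETH) \cite{IP} implies that 3-SAT with $n$ variables cannot be solved in time $2^{o(n)}$. We put $\mathrm{SUBEXP}=\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{n^\varepsilon})$.

\subsection{Monomials and Horn formulas}

We write $[k]=\{1,\dots,k\}$. For a statement $P$ we write $[P]$ for its truth value, $0$ or $1$. A Boolean function is identified with the set on which it equals $1$.

A \emph{monomial} is the constant $0$ or a product of Boolean variables, possibly the empty product. If $m$ and $m'$ are monomials, then each of
$$[m=m'],\qquad[m=m'=0],\qquad[m=m'=1]$$
is a Horn formula of polynomial size. Satisfiability of Horn formulas is decidable in polynomial time. So are implication and equivalence, since the negation of a clause is a conjunction of literals.

\section{Gate systems}

In this section we introduce the objects from which our languages are built, and we state everything we need to know about them.

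\subsection{Gates and circuits}

A \emph{gate system} $\G$ consists of pairwise disjoint finite nonempty sets $A_0,\dots,A_m$, called \emph{sorts}, with $|A_0|\ge2$, and finitely many \emph{gates}. A gate is a partial map
$$f\colon A_{s_1}\times\dots\times A_{s_r}\to A_s,\qquad r\ge0.$$
A gate with $r=0$ is an element of $A_s$ and is called a \emph{constant}.

A \emph{circuit} is a finite acyclic network with one output node, to which all nodes lead. Each node is a variable or a gate applied to earlier nodes of the appropriate sorts. All variables have sort $A_0$. A circuit is \emph{total} if, under every assignment of elements of $A_0$ to the variables, every gate is applied inside its domain. Two circuits are \emph{equivalent} if both are total and they compute the same function. The problem $\EQ(\G)$ asks whether two given circuits with the same output sort are equivalent.

\subsection{The language of a gate system}

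Let $D=A_0\cup\dots\cup A_m\cup\{*\}$, where $*$ is a new element. Put $B_0=D$, and $B_s=A_s\cup\{*\}$ for $s>0$. For a gate $f$ as above, let $R_f$ consist of the tuples
$$(a_1,\dots,a_r,b)\in B_{s_1}\times\dots\times B_{s_r}\times B_s$$
satisfying the following condition: if $a_i\in A_{s_i}$ for all $i$, then $f(a_1,\dots,a_r)$ is defined and equals $b$. The language $\Gamma(\G)$ consists of all the relations $R_f$ and the relation $\{*\}$.

Define $x\sqcap y=x$ if $x=y$, and $x\sqcap y=*$ otherwise. This semilattice operation is a polymorphism of $\Gamma(\G)$. Indeed, it preserves every $B_s$. If the meet of two tuples of $R_f$ has its first $r$ entries in the sorts $A_{s_i}$, then the two tuples agree in these entries, so they are equal.

\subsection{The gate system $\G_k$}

Fix $k\ge1$. The sorts of $\G_k$ are disjoint copies of the following sets, where $j\in[k]$:
\begin{align*}
A_0=C_0&:\quad\{0,1\}^3,\text{ with elements written }(p,q,h);\\
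C_j&:\quad\{0,1\}^2,\text{ with elements written }(p,q);\\
T_j,\ U_j&:\quad\{(p,q,e,t)\in\{0,1\}^4\mid t\le e,\ pq\le e\};\\
W&:\quad\{0,1,\bot\}.
\end{align*}
Every element of every sort is a constant of $\G_k$. The other gates are listed below. Primed letters denote the coordinates of the second argument.
\begin{itemize}
\item For $\gamma\in\{0,1\}$, the gate $\gand_j^\gamma\colon T_j\times C_{j-1}\to T_j$ returns
$$\bigl(pp',\ qq',\ e\cdot[p'=q'],\ t\cdot[p'=q'=\gamma]\bigr).$$
It is always defined.
\item The gate $\gor_j\colon U_j\times T_j\to U_j$ returns $(pp',\,qq',\,ee',\,t\vee t')$. It is defined when $t\vee t'\le ee'$.
\item The gate $\gcert_j\colon U_j\to C_j$ returns $(p,q)$. It is defined when $t=e$.
\item The gate $\gread\colon C_k\times A_0\to W$ returns $\bot$ if $pq=0$, and $h'$ if $pq=1$. It is defined when $pq\le p'q'$.
\item The gate $\gnand\colon W\times W\to W$ returns $\bot$ if both arguments are $\bot$, and their Boolean NAND if neither is. Otherwise it is undefined.
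\end{itemize}
In each case the returned value satisfies the inequalities that define its sort. We put $\Gamma_k=\Gamma(\G_k)$. The sorts $T_j$ and $U_j$ have 11 elements each, so the domain has $8+26k+3+1=26k+12$ elements.

We write the value of a variable $x$ as $(a_x,b_x,h_x)$. For a node $c$ we denote by $p_c,q_c,e_c,t_c$ those coordinates that it has, regarded as functions of the assignment. Thus $p_x=a_x$ and $q_x=b_x$. We define these functions by the formulas above even if the circuit is not total. By induction, $p_c$ is a monomial in the bits $a_x$, and $q_c$ is a monomial in the bits $b_x$. Both monomials can be computed in polynomial time.

Informally, a node of sort $C_j$ represents a set of variables whose size has been certified. The bits $a_x$ and $b_x$ serve to check the certificates. The bits $h_x$ are the inputs of an arbitrary Boolean circuit built in the sort $W$.

\subsection{Properties of gate systems}

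The statements of this subsection are proved in Section~\ref{Proofs}. The first one says that quantifiers, in any order, add nothing to circuit equivalence.

\begin{thm}\label{Transfer}
Let $\G$ be a gate system.
\begin{enumerate}
\item[(1)] $\EQ(\G)$ reduces to $\QCSP(\Gamma(\G))$ by a polynomial-time many-one reduction that produces sentences with prefix $\forall^*\exists^*$.
\item[(2)] $\QCSP(\Gamma(\G))$ reduces to $\EQ(\G)$ by a conjunctive reduction.
\end{enumerate}
\end{thm}

The next lemma shows that in $\G_k$ only the sort $W$ can cause any difficulty.

\begin{lem}\label{Easy}
One can decide in polynomial time whether a circuit over $\G_k$ is total, and whether two total circuits with the same output sort, different from $W$, are equivalent.
\end{lem}

The last two lemmas determine how many variables a certified set can have.

\begin{lem}\label{Small}
Let $c$ be a node of sort $C_j$ in a total circuit over $\G_k$ with at most $N$ nodes, where $N\ge2$. If $p_cq_c$ is not identically $0$, then there is a set $S$ of variables such that
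$$p_c=\prod_{x\in S}a_x,\qquad q_c=\prod_{x\in S}b_x,\qquad |S|\le\log^jN.$$
\end{lem}

\begin{lem}\label{Large}
Given $L\ge1$ and a set $S$ of $L^k$ variables, one can construct in time $2^{O(L)}$ a total circuit over $\G_k$ whose output $c$ has sort $C_k$ and satisfies $p_c=\prod_{x\in S}a_x$ and $q_c=\prod_{x\in S}b_x$.
\end{lem}

\section{Complexity of the QCSP}

In this section we use the statements above to prove Theorem~\ref{Main}, and then draw conclusions about the classification of the QCSP.

\subsection{Hardness result}

\begin{lem}\label{Encode}
Given $L\ge1$ and a Boolean circuit $F$ with at most $L^k$ inputs, one can construct, in time polynomial in $2^L+|F|$, a $\forall^*\exists^*$ sentence over $\Gamma_k$ that is true if and only if $F$ is unsatisfiable.
\end{lem}

\begin{proof}
We may assume that $F$ is built from its inputs by NAND gates. Let $F_0$ be such a circuit, on one of the same inputs, that computes the constant $0$. Choose a set $S$ of $L^k$ variables containing the inputs of $F$, and take the node $c$ from Lemma~\ref{Large}.

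In $F$ and in $F_0$ replace every input $x$ by $\gread(c,x)$ and every gate by $\gnand$. The two resulting circuits are total. If $p_cq_c=0$, both return $\bot$. If $p_cq_c=1$, they return the values of $F$ and $F_0$ on the bits $h_x$. These bits are independent of the bits $a_x,b_x$, so the circuits are equivalent exactly when $F$ is unsatisfiable. It remains to apply Theorem~\ref{Transfer}(1).
\end{proof}

\subsection{Upper bound}

\begin{lem}\label{Upper}
$\EQ(\G_k)$ belongs to $\cob_k$.
\end{lem}

\begin{proof}
By Lemma~\ref{Easy} we only need to compare two total circuits with output sort $W$. Consider one of them, and let it have at most $N$ nodes, $N\ge2$.

Its nodes of sort $W$ are constants, $\gread$ gates and $\gnand$ gates, and they lead to the output through $\gnand$ gates only. By totality, they all take the value $\bot$ on the same assignments. Let $d$ be the function that equals $0$ on these assignments and $1$ on the others. If the circuit contains a constant of sort $W$, then $d$ is constant. For every node $\gread(c,x)$ we have $d=p_cq_c$. So $d$ is a monomial, computable in polynomial time.

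If $d=0$, the circuit always returns $\bot$. Otherwise Lemma~\ref{Small} gives
$$d=\prod_{x\in S}a_xb_x,\qquad|S|\le\log^kN.$$
If $\gread(c,x)$ is a node and $x$ is a variable, then $d\le a_xb_x$ by totality, and therefore $x\in S$. Hence, on the assignments with $d=1$, the output is the value of a Boolean circuit whose inputs are constants and bits $h_x$ with $x\in S$.

Now take the two given circuits. If their monomials $d$ differ, they are inequivalent. If both monomials are $0$, they are equivalent. In the remaining case they have the same set $S$, and they are inequivalent exactly when the two Boolean circuits differ on some input. Such an input can be guessed with $|S|\le\log^kN$ bits.
\end{proof}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem~\ref{Main}]
The stated properties of $\Gamma_k$ hold by its construction. By Theorem~\ref{Transfer}(2) and Lemma~\ref{Upper}, $\QCSP(\Gamma_k)$ is in $\cob_k$.

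Let $X\in\beta_k$ be given by a predicate $V$ and a constant $c$. For an input $x$ we construct in polynomial time a Boolean circuit $F$ that computes $V(x,y)$ from $y$. It has at most $L^k$ inputs for some $L=O(\log|x|)$. Lemma~\ref{Encode} gives, in polynomial time, a $\forall^*\exists^*$ sentence that is true exactly when $x\notin X$.
\end{proof}

In the next two corollaries, hardness and equivalence refer to polynomial-time Turing reductions. A problem that is complete for one of the six classes other than P in Question~\ref{Q} is NP-hard in this sense. Note that solvability in time $2^{O(\log^kN)}$ is preserved by such reductions.

\begin{cor}\label{ETH}
Assume ETH and let $k\ge2$. Then
\begin{enumerate}
\item[(1)] $\QCSP(\Gamma_k)$ is solvable in time $2^{O(\log^kN)}$, but not in time $2^{o(\log^kN)}$;
\item[(2)] $\QCSP(\Gamma_k)$ is not in {\rm P}, and it is neither {\rm NP}-hard nor {\rm coNP}-hard;
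\item[(3)] $\QCSP(\Gamma_k)$ reduces to $\QCSP(\Gamma_{k+1})$, but not conversely.
\end{enumerate}
\end{cor}

\begin{proof}
The upper bound in (1) follows from Theorem~\ref{Main}. A 3-CNF with $n$ variables and no repeated clauses has size polynomial in $n$. Apply Lemma~\ref{Encode} to it with $L=\lceil n^{1/k}\rceil$. In time $2^{O(L)}$ we get a sentence of size $N$ with $\log^kN=O(n)$. So an algorithm with running time $2^{o(\log^kN)}$ would solve 3-SAT in time $2^{o(n)}$.

By (1), the problem is not in P. If it were NP-hard or coNP-hard, then 3-SAT would be solvable in quasi-polynomial time. This proves (2). Claim (3) follows from $\cob_k\subseteq\cob_{k+1}$ and from (1), applied to $k$ and to $k+1$.
\end{proof}

\begin{cor}\label{Subexp}
Assume that $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. Then no problem $\QCSP(\Gamma_k)$ is {\rm NP}-hard or {\rm coNP}-hard, and every equivalence class contains only finitely many of these problems. In particular, all but finitely many of them are outside {\rm P}, and both parts of Question~\ref{Q} have a negative answer.
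\end{cor}

\begin{proof}
If one of the problems were NP-hard or coNP-hard, then every problem in NP would be solvable in quasi-polynomial time.

Suppose that $\QCSP(\Gamma_k)$ is equivalent to $\QCSP(\Gamma_{k_0})$ for infinitely many $k$. For each such $k$ it is solvable in time $2^{O(\log^{k_0}N)}$. By Lemma~\ref{Encode} with $L=\lceil n^{1/k}\rceil$, satisfiability of Boolean circuits of size $n$ is then decidable in time $2^{O(n^{k_0/k})}$. Since $k$ is arbitrarily large, $\mathrm{NP}\subseteq\mathrm{SUBEXP}$.
\end{proof}

\subsection{Other problems expressible as QCSPs}

Theorem~\ref{Transfer} also shows that any classification of the QCSP has to cover several well-studied problems. \emph{Circuit equivalence} over a finite algebra with finitely many basic operations asks whether two circuits, built from these operations and constants, compute the same function \cite{IKK}. \emph{Monotone duality} asks whether a monotone DNF and a monotone CNF define the same function. It is solvable in time $N^{o(\log N)}$ \cite{FK}. The \emph{surjective CSP} over a finite language $\Delta$ asks whether an instance of $\CSP(\Delta)$ has a solution that uses every element of the domain \cite{BKM}.

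\begin{thm}
Each of the following problems is polynomial-time Turing equivalent to $\QCSP(\Gamma)$ for some finite language $\Gamma$ with a semilattice polymorphism:
\begin{enumerate}
\item[(1)] circuit equivalence over a fixed finite algebra with at least two elements;
\item[(2)] monotone duality;
\item[(3)] the surjective CSP over a fixed finite language.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{Transfer}, it is enough to find a gate system $\G$ for which $\EQ(\G)$ is equivalent to the problem.

(1). The algebra with its constants is a gate system with one sort.

(2). Take $A_0=\{0,1\}$ and four more copies of $\{0,1\}$, for terms, DNFs, clauses and CNFs, together with all constants. Four gates add a variable to a term, a term to a DNF, a variable to a clause, and a clause to a CNF. One more gate takes a DNF and a CNF, is defined when their values are equal, and returns the only element of a new sort. Circuits of the first five sorts are total. They can be compared in polynomial time by comparing their minimal terms or clauses. A circuit ending in the last gate is total exactly when its two arguments form a positive instance of monotone duality.

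(3). Let $\Delta$ have domain $B$ and maximal arity $r$. We may assume that $B$ itself is a unary relation of $\Delta$, so that every variable of an instance occurs in an atom. Put $A_0=B\times2^{[r]}$. The elements of a second sort $E$ are the sets of formal expressions $R(c_1,\dots,c_n)$, where $R\in\Delta$ is $n$-ary and $c_i\in A_0$. For each $R$ a gate maps $(c_1,\dots,c_n)$ to $\{R(c_1,\dots,c_n)\}$, and another gate computes the union of two sets.

A circuit of sort $E$ thus describes a set of atoms. Two such circuits are equivalent only if their sets of atoms coincide. Indeed, suppose that $R(x_1,\dots,x_n)$ occurs in just one of them. Give each variable $x$ a value with second coordinate $\{i\mid x_i=x\}$. Then the expression produced by this atom is produced by no other atom.

Finally, add a gate from $E$ to a one-element sort. It is undefined exactly on the sets in which the first coordinates satisfy all the atoms and cover $B$. A circuit ending in this gate is total exactly when its atoms have no surjective solution.
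\end{proof}

\section{Proofs of the properties}\label{Proofs}

In this section we prove Theorem~\ref{Transfer} and Lemmas~\ref{Easy}--\ref{Large}.

\subsection{From sentences to circuits}

Consider a sentence $\Psi$ over $\Gamma(\G)$. In an atom $R_f(u_1,\dots,u_r,v)$, where $f\colon A_{s_1}\times\dots\times A_{s_r}\to A_s$, we say that $u_i$ occupies a position of sort $A_{s_i}$ and $v$ a position of sort $A_s$.

We \emph{mark} some variables $v$ of $\Psi$ with a sort and a circuit $K_v$. First, every universal variable $v$ is marked with the sort $A_0$ and the circuit $K_v=v$. An atom $R_f(u_1,\dots,u_r,v)$ is called \emph{active} if each $u_i$ is marked with the sort $A_{s_i}$. While there is an active atom whose last variable $v$ is unmarked, we choose one, and mark $v$ with the output sort of $f$ and the circuit
$$K_v=f(K_{u_1},\dots,K_{u_r}).$$
The circuits share their nodes, so the procedure takes polynomial time. The variables of all these circuits are universal variables of $\Psi$. When we say that a total circuit \emph{depends} on a variable, we mean that its function does.

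\begin{lem}\label{Criterion}
The sentence $\Psi$ is true if and only if the following conditions hold.
\begin{enumerate}
\item[(a)] A marked variable occupies only positions of its own sort or of sort $A_0$, and it occurs in no atom $v=*$. The last variable of an active atom has the output sort of the corresponding gate.
\item[(b)] For every active atom $R_f(u_1,\dots,u_r,v)$, the circuits $f(K_{u_1},\dots,K_{u_r})$ and $K_v$ are equivalent.
\item[(c)] For every marked existential variable $v$, the circuit $K_v$ does not depend on any universal variable quantified after $v$.
\end{enumerate}
\end{lem}

\begin{proof}
$\Rightarrow$. Fix a winning strategy. Let the universal player play an arbitrary assignment $\alpha$ with values in $A_0$. By induction on the order of marking, for every marked $v$ the circuit $K_v$ is defined at $\alpha$, and $v$ receives the value $K_v(\alpha)$. Since all the atoms are satisfied, we get (a) and (b). The move at $v$ is determined by the earlier moves, which gives (c).

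$\Leftarrow$. By (b), all the circuits $K_v$ are total. In a play, call a marked variable $v$ \emph{good} if every universal variable on which $K_v$ depends receives a value from $A_0$. Let $\alpha$ be the assignment played by the universal player, with all values outside $A_0$ replaced by one fixed element of $A_0$. The existential player plays $K_v(\alpha)$ at a good variable $v$, and $*$ at all her other variables. By (c), she can determine each move from the earlier ones.

Since $|A_0|\ge2$, a universal variable is good exactly when its value is in $A_0$. Therefore every good variable $v$ has the value $K_v(\alpha)$. Conversely, a variable whose value lies in a sort $A_s$ is good and marked with $A_s$, unless it is universal and $s>0$.

We check the atoms. By (a), the variable of an atom $v=*$ is unmarked, so its value is $*$. A variable in a position of sort $A_s$ with $s>0$ is unmarked or marked with $A_s$. So it is existential, and its value is in $B_s$.

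Now consider an atom $R_f(u_1,\dots,u_r,v)$ in which the value of every $u_i$ lies in $A_{s_i}$. By the above, every $u_i$ is good and marked with $A_{s_i}$, so the atom is active. By (b), $K_v$ computes the same function as $f(K_{u_1},\dots,K_{u_r})$. Hence $K_v$ depends only on variables on which some $K_{u_i}$ depends, and $v$ is good. Its value is
$$K_v(\alpha)=f\bigl(K_{u_1}(\alpha),\dots,K_{u_r}(\alpha)\bigr),$$
so the atom is satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Transfer}]
(1). Take two circuits that have only their variables in common. If both outputs are variables, the answer is immediate. Otherwise, quantify the variables universally, and then introduce an existential variable for every gate node. For every gate node write the corresponding atom $R_f$. Use one and the same variable for the two outputs; it is universal if one of the outputs is a variable.

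In this sentence every variable is marked with the sort of its node, and every atom of the form $R_f$ is active. Condition (a) holds. Condition (c) is vacuous. Condition (b) says that both circuits are total and compute the same function.

(2). Condition (a) is checked directly. Condition (b) is a list of instances of $\EQ(\G)$. Given (b), condition (c) for $v$ says that $K_v$ is equivalent to its copy in which the universal variables quantified after $v$ are replaced by fresh variables. This is again an instance of $\EQ(\G)$.
\end{proof}

\subsection{Blocks}

From now on all circuits are over $\G_k$. Fix a set of variables containing those of the circuits under consideration. We write $a$ and $b$ for the vectors of the bits $a_x$ and $b_x$. A \emph{rectangle} is a set $P\times Q$ of pairs $(a,b)$.

Let $u$ be a node of sort $U_j$. It is the end of a chain of $\gor_j$ gates that starts at a constant. This constant and the second arguments of these gates are called the \emph{terms} of $u$. Every term of sort $T_j$ is in turn the end of a chain of $\gand_j$ gates that starts at a constant. The second arguments of all these $\gand_j$ gates are called the \emph{members} of $u$. They are nodes of sort $C_{j-1}$. The chains may have length zero.

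Let $M$ be the set of members of $u$. Let $\kappa_p,\kappa_q,\kappa_e$ be the products of the coordinates $p,q,e$ of the constants at which all these chains start. Then
\begin{equation}\label{Formulas}
p_u=\kappa_p\prod_{g\in M}p_g,\qquad
q_u=\kappa_q\prod_{g\in M}q_g,\qquad
e_u=\kappa_e\prod_{g\in M}[p_g=q_g],\qquad
t_u=\bigvee_\sigma t_\sigma,
\end{equation}
where $\sigma$ ranges over the terms of $u$. Each $t_\sigma$ is the product of a constant and of some factors $[p_g=q_g=\gamma]$ with $g\in M$ and $\gamma\in\{0,1\}$. In particular, $e_u$ and all $t_\sigma$ are Horn formulas. The same is true of the coordinates $e$ and $t$ of every node of sort $T_j$.

For $\pi\in\{0,1\}^M$ put
$$E_\pi=\{(a,b)\mid p_g(a)=q_g(b)=\pi_g\text{ for all }g\in M\}.$$
If $\kappa_e=1$, the nonempty sets $E_\pi$ are called the \emph{blocks} of $u$. If $\kappa_e=0$, then $u$ has no blocks.

\begin{lem}\label{Blocks}
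Let $u$ be a node of sort $U_j$.
\begin{enumerate}
\item[(1)] The set $e_u$ is the disjoint union of the blocks of $u$, and the blocks are the maximal nonempty rectangles contained in $e_u$.
\item[(2)] If $t_u\le e_u$, then for every term $\sigma$ the set $t_\sigma$ is empty or a block.
\item[(3)] The vectors $\pi$ that correspond to blocks can be listed with polynomial delay.
\end{enumerate}
\end{lem}

\begin{proof}
If $\kappa_e=0$, then $e_u$ is empty and the claims are trivial. Assume that $\kappa_e=1$.

(1). By \eqref{Formulas}, $e_u$ is the union of the sets $E_\pi$. Each $E_\pi$ is a rectangle $P_\pi\times Q_\pi$. The sets $P_\pi$ are pairwise disjoint, and so are the sets $Q_\pi$. Therefore every nonempty rectangle inside $e_u$ lies in a single block.

(2). The set $t_\sigma$ is a rectangle inside $e_u$. If it is nonempty, it lies in a block. Membership in $t_\sigma$ is determined by the values $p_g(a)$ and $q_g(b)$ for $g\in M$, and these values are constant on a block. So $t_\sigma$ is the whole block.

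(3). Choose the coordinates of $\pi$ one at a time. A partial choice extends to a vector with $E_\pi\ne\varnothing$ exactly when the Horn formula $e_u\wedge\bigwedge[p_g=q_g=\pi_g]$ is satisfiable, where $g$ ranges over the coordinates already chosen. So depth-first search meets no dead ends.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Easy}]
To decide totality, we examine the gates in a topological order. At each gate we may assume that the circuits computing its arguments are total. Constants and $\gand_j$ gates need no check.

An $\gor_j$ gate with output $u$ is always defined exactly when $t_\sigma\le e_u$ for every term $\sigma$ of $u$. These are implications between Horn formulas.

Consider a gate $\gcert_j(u)$. Since $u$ is computed by a total circuit, $t_u\le e_u$. By Lemma~\ref{Blocks}, $t_u=e_u$ holds exactly when the number of blocks equals the number $n$ of distinct nonempty sets $t_\sigma$. We find $n$ by Horn satisfiability and equivalence tests. Then we list the blocks until they are exhausted or $n+1$ of them have appeared.

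A gate $\gread(c,x)$ requires $p_cq_c\le p_xq_x$, which is a comparison of monomials. For a node $w$ of sort $W$ computed by a total circuit, the function $[w\ne\bot]$ is a monomial. It is constant if $w$ is a constant, it is $p_cq_c$ if $w=\gread(c,x)$, and it is inherited from the arguments if $w$ is a $\gnand$ gate. A $\gnand$ gate is always defined exactly when the monomials of its two arguments are equal.

Now we compare two total circuits. For the sort $A_0$ this is trivial. For $C_j$ we compare the monomials $p$ and $q$. For $T_j$ we also compare the Horn formulas $e$ and $t$. For outputs $u,u'$ of sort $U_j$ we first compare $p$, $q$ and $e$. If $e_u=e_{u'}$, then $u$ and $u'$ have the same blocks by Lemma~\ref{Blocks}(1). By Lemma~\ref{Blocks}(2), $t_u=t_{u'}$ then holds exactly when the terms of $u$ and the terms of $u'$ define the same nonempty sets. This is decided by Horn satisfiability and equivalence tests.
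\end{proof}

\subsection{The size of a certified set}

\begin{proof}[Proof of Lemma~\ref{Small}]
We use induction on $j$. If $c$ is a constant, then $p_c=q_c=1$ and we take $S=\varnothing$. If $c$ is a variable, we take $S=\{c\}$. This covers the case $j=0$.

Let $c=\gcert_j(u)$, and use the notation of \eqref{Formulas}. Since $p_uq_u$ is not identically $0$, we have $\kappa_p=\kappa_q=1$. So every constant starting one of the chains has $p=q=1$. By the definition of the sorts it also has $e=1$, and hence $\kappa_e=1$. For the same reason, no member $g$ has $p_gq_g$ identically $0$. By the inductive hypothesis, $p_g$ and $q_g$ are the products of the bits $a_x$ and $b_x$ over one set $S_g$, with $|S_g|\le\log^{j-1}N$. Put $S=\bigcup_{g\in M}S_g$. Then $p_c$ and $q_c$ have the required form.

Choose members $g_1,\dots,g_m$ such that $S=S_{g_1}\cup\dots\cup S_{g_m}$ and none of them can be omitted. For every $i$ there is a variable $x_i\in S_{g_i}$ that belongs to no $S_{g_l}$ with $l\ne i$. For $I\subseteq[m]$, put $a_x=b_x=0$ if $x\in\{x_i\mid i\in I\}$, and $a_x=b_x=1$ otherwise. The pair $(a,b)$ belongs to $e_u$, and $p_{g_i}(a)=0$ exactly when $i\in I$. Different sets $I$ therefore give pairs in different blocks. Thus $u$ has at least $2^m$ blocks.

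The circuit is total, so $t_u=e_u$. By Lemma~\ref{Blocks}, every block equals $t_\sigma$ for some term $\sigma$. The terms are nodes of the circuit, so $2^m\le N$. Consequently
$$|S|\le m\log^{j-1}N\le\log^jN.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Large}]
Index the variables of $S$ by the words of length $k$ over the alphabet $[L]$. For every word $\rho$ of length $k-j$, where $0\le j\le k$, we construct a node $c_\rho$ of sort $C_j$. Its monomials $p$ and $q$ will be the products of the bits $a_x$ and $b_x$ over the variables whose index begins with $\rho$. For $j=0$ we take the variable itself.

Let $j\ge1$, and write $g_i=c_{\rho i}$ for $i\in[L]$. For each $\pi\in\{0,1\}^L$, start from the constant $(1,1,1,1)\in T_j$ and apply the gates $\gand_j^{\pi_i}(\,\cdot\,,g_i)$ for $i=1,\dots,L$. All the resulting nodes have the same first three coordinates
$$\prod_ip_{g_i},\qquad\prod_iq_{g_i},\qquad e=\prod_i[p_{g_i}=q_{g_i}].$$
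The last coordinate is $\prod_i[p_{g_i}=q_{g_i}=\pi_i]$, which is at most $e$.

Starting from the constant $(1,1,1,0)\in U_j$, join these $2^L$ nodes by $\gor_j$ gates. All these gates are always defined. The last node $u$ satisfies $t_u=e_u$, because every $\pi$ has been used. So $c_\rho=\gcert_j(u)$ is always defined as well, and it has the required monomials.

The output is the node $c_\rho$ for the empty word $\rho$. There are at most $kL^{k-1}$ words of length less than $k$, and each contributes $O(L2^L)$ nodes. For fixed $k$ the construction takes time $2^{O(L)}$.
\end{proof}

\end{document}
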